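\documentclass[11pt,a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Mat}{Mat}
\newcommand{\Hb}{\Hom^\bullet}
\newcommand{\Kn}{K_{\mathrm{num}}}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}

\title{The non-existence of minimal categorical resolutions of singularities}
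\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kuznetsov, following Bondal and Orlov, conjectured that every quasi-projective scheme has a minimal categorical resolution of singularities. We prove that a complex projective scheme has one if and only if it is smooth. For singular varieties with a projective crepant resolution, the conjecture fails even among resolutions which are linear over the variety. For a quintic threefold with a triple point, it fails among the linear admissible subcategories of a single geometric resolution. All our counterexamples admit Bridgeland stability conditions.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection*{Minimal categorical resolutions}

A singular surface has a smallest resolution, while a singular threefold in general does not. Bondal and Orlov \cite[Section 5]{BO} proposed that derived categories repair this defect. In Kuznetsov's formalization \cite{K08,K14}, a \emph{categorical resolution} of a scheme $Y$ is a smooth triangulated category $\cT$ with adjoint functors
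\[
\pi^*\colon\Perf(Y)\to\cT,\qquad \pi_*\colon\cT\to D^b(Y),\qquad \pi_*\pi^*\cong\mathrm{id}.
\]
It \emph{dominates} a second resolution $\cM$ if there is a fully faithful functor $\cM\to\cT$ commuting with the pushforwards. A resolution is \emph{minimal} if every resolution dominates it.

\begin{conjecture}[{\cite[Conjecture 3.2]{K14}, after \cite{BO}}]\label{conj}
Every quasi-projective scheme has a minimal categorical resolution.
\end{conjecture}

In the earlier versions \cite{BO,K08} the embedding is not required to commute with pushforward. A crepant resolution, when there is one, is expected to be the minimal resolution \cite[Conjecture 4.10]{K08}.

The conjecture underlies the categorical approach to the minimal model program, in which minimal resolutions are to replace varieties with terminal singularities. The evidence for it includes the derived equivalence of the projective crepant resolutions of a threefold \cite{Br02} and the resolutions attached to Lefschetz decompositions \cite{K08}. Abuaf \cite{Ab} proved a weak form of minimality for connected strongly crepant resolutions. A recent instance of the expectation can be found in \cite{Cr}.

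\subsection*{Bondal's quiver and its regradings}

Bondal's counterexample to the Jordan--H\"older property is a quiver with relations on three vertices, together with an exceptional representation $P$ such that $P^\perp$ has no exceptional objects \cite{K13}. Haiden and Wu \cite{HW} study $P^\perp$ as the Fukaya category of a torus with one boundary component. They show that it has no stability condition, and that it acquires one when the grading of the quiver is changed. The Jordan--H\"older property therefore fails even for decompositions which are \emph{polarizable} in the sense of Halpern-Leistner \cite{HL}, meaning that all factors admit stability conditions.

We apply this mechanism to resolutions. The category $P^\perp$ is built from $D^b(\PP^1)$ and two skyscraper sheaves. In the same way, any smooth and proper category $\cD$ with objects $Q,G$ such that $\Hb(Q,G)=0$ gives a category $\cT(Q,G)$, with the same Grothendieck group as $\cD$. If $\cD$ resolves $Y$ and $\pi_*G=0$, then $\cT(Q,G)$ resolves $Y$ as well. The regrading of \cite{HW} becomes a shift of $G$, and after a large shift a stability condition passes from $\cD$ to $\cT(Q,G)$.

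The construction has other close precedents. Alexeev and Kuznetsov \cite[Section 4]{AK} find exotic exceptional objects in gluings and study their orthogonals. Orlov \cite{O23,O24} builds smooth algebras, and noncommutative resolutions of singular curves, by iterated twisted tensor products. Our contribution is to show that such categories obstruct minimality.

\subsection*{Every singular projective scheme is a counterexample}

We work over $\CC$. Our main result decides Conjecture~\ref{conj} for all projective schemes.

\begin{theorem}[Theorem~\ref{thm:main}]\label{intro:main}
Let $Y$ be a singular projective scheme. There are categorical resolutions $\cT_1,\cT_2,\dots$ of $Y$ such that any given categorical resolution is dominated by only finitely many of them. Consequently, a projective scheme has a minimal categorical resolution if and only if it is smooth.
\end{theorem}

So the conjecture cannot be saved by allowing finitely many minimal models, by bounding the dimension, or by restricting to mild singularities. Moreover, each $\cT_v$ is admissible in the derived category of a smooth projective variety, has $D^b(Y)$ as a Verdier quotient, and admits a stability condition.

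Additive invariants do not distinguish the $\cT_v$. The invariant we use is the least dimension of $\Hb(N,N)$, where $N$ runs over the lifts of a fixed generator of $D^b(Y)$. We prove that it tends to infinity with $v$.

\subsection*{Linear and geometric counterexamples}

One often asks a resolution to be \emph{$Y$-linear}, that is, a module category over $\Perf(Y)$. The construction of the $\cT_v$ does not provide this structure. When $Y$ has a crepant resolution, a variant of it does.

\begin{theorem}[Theorem~\ref{thm:linear}]\label{intro:linear}
Let $Y$ be a singular normal projective Gorenstein variety with a projective crepant resolution $Z$. There is a $Y$-linear categorical resolution $\cT$, admitting a stability condition, such that no $Y$-linear resolution embeds $Y$-linearly into both $D^b(Z)$ and $\cT$. If $\omega_Y\cong\cO_Y$, then no categorical resolution embeds into both in any way.
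\end{theorem}

For instance, a quartic surface with one node has no resolution which embeds into all others, even if compatibility with pushforward is dropped.

The narrowest class considered in \cite{K14} consists of the $Y$-linear admissible subcategories of geometric resolutions. The conjecture fails there too.

\begin{theorem}[Theorem~\ref{thm:geom}]\label{intro:geom}
Let $Y\subset\PP^4$ be a general quintic with a triple point, and let $Z$ be its crepant blowup at that point. There is a projective resolution $X\to Y$ with polarizable semiorthogonal decompositions
\[
D^b(X)=\langle D^b(Z),E_1,\dots,E_8\rangle=\langle\cT,E'_1,\dots,E'_8\rangle,
\]
where the $E_i,E_i'$ are exceptional, $\cT$ is a $Y$-linear weakly crepant categorical resolution, and no categorical resolution embeds into both $D^b(Z)$ and $\cT$.
\end{theorem}

These results do not address whether $D^b(Z)$ embeds into $D^b(X)$ for every \emph{commutative} resolution $X$. They also leave the following undecided.

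\begin{question}
Does some singular projective variety $Y$ have a resolution which is minimal among the $Y$-linear ones, with respect to $Y$-linear embeddings?
\end{question}

\subsection{Contents}

Section~\ref{sec:pre} fixes conventions and states the results we quote. Section~\ref{sec:constr} constructs $\cT(Q,G)$ and establishes its basic properties. The three theorems are proved in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:pre}

Categories and functors are $\CC$-linear. Functors are exact and derived, and an \emph{embedding} is a fully faithful functor. We write $\Hb(A,B)=\bigoplus_i\Hom(A,B[i])[-i]$, and $\dim$ means total dimension. The thick subcategory generated by $A$ is $\langle A\rangle$. Its subcategory $\langle A\rangle_n$ consists of the summands of $n$-step extensions of finite sums of shifts of $A$.

\subsection{Smooth and proper categories}

A \emph{smooth and proper category} is an idempotent complete triangulated category with a smooth and proper dg enhancement. Such a category $\cD$ has finite-dimensional $\Hb$, a Serre functor, and a \emph{strong generator}, that is, an object $R$ with $\cD=\langle R\rangle_n$ for some $n$. By \cite{BV} it is saturated, so its image under an embedding into another such category is admissible. We write $\chi$ for the Euler form and $\Kn(\cD)$ for the quotient of $K_0(\cD)$ by its radical.

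We will use a standard property of Verdier quotients:
\begin{equation}\label{verdier}
\Hb_{\cD}(A,A')\cong\Hb_{\cD/\langle B\rangle}(A,A')\quad\text{if }\Hb(A,B)=0\text{ or }\Hb(B,A')=0.
\end{equation}
The next lemma is Bridgeland's indecomposability argument.

\begin{lemma}\label{lem:indec}
Let $Z$ be a connected smooth projective variety and $\cM\neq0$ a smooth and proper category. An embedding $\cM\to D^b(Z)$ whose image is stable under $-\otimes\omega_Z^{\pm1}$ is an equivalence.
\end{lemma}

\begin{proof}
The image is admissible, and its two orthogonals coincide by Serre duality. Since $Z$ is connected, $D^b(Z)$ has no nontrivial orthogonal decomposition \cite{Br99}.
\end{proof}

A \emph{stability condition} \cite{Br07} is given by the heart of a bounded t-structure and a stability function on it with the Harder--Narasimhan and support properties.

\begin{theorem}[Li \cite{Li}]\label{thm:li}
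The category $D^b(Z)$ admits a stability condition for every smooth projective variety $Z$.
\end{theorem}

\subsection{Categorical resolutions}

Let $Y$ be a projective scheme, possibly non-reduced.

\begin{definition}[{cf.\ \cite{K08,K14}}]
A \emph{categorical resolution} of $Y$ is a smooth and proper category $\cT$ with functors $\pi^*\colon\Perf(Y)\to\cT$ and $\pi_*\colon\cT\to D^b(Y)$ and a natural isomorphism $\Hom(\pi^*F,N)\cong\Hom(F,\pi_*N)$ whose unit $F\to\pi_*\pi^*F$ is invertible. It is \emph{weakly crepant} if also $\Hom(N,\pi^*F)\cong\Hom(\pi_*N,F)$ naturally.
\end{definition}

\begin{theorem}[Efimov \cite{Ef}]\label{thm:ef}
There are a smooth proper variety $Z$ and an object $G\in D^b(Z)$ such that $D^b(Y)\simeq D^b(Z)/\langle G\rangle$.
\end{theorem}

\begin{theorem}[Lank--Olander \cite{LO}]\label{thm:lo}
If $F\in D^b(Y)$ and $\Perf(Y)\subset\langle F\rangle_n$, then $D^b(Y)=\langle F\rangle_n$.
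\end{theorem}

\begin{lemma}\label{lem:start}
There is a categorical resolution $\cD=D^b(Z)$ of $Y$, with $Z$ smooth and projective, such that $\pi_*$ induces an equivalence $\cD/\langle G\rangle\simeq D^b(Y)$ for some $G\in\cD$.
\end{lemma}

\begin{proof}
Start from Theorem~\ref{thm:ef} and choose a birational morphism $Z'\to Z$ with $Z'$ smooth and projective. Its pushforward is a Verdier quotient whose kernel is admissible, hence generated by one object. So we may assume that $Z$ is projective. Let $\pi_*$ be the quotient functor.

For $F\in\Perf(Y)$ the functor $\Hom(F,\pi_*-)$ is of finite type. It is therefore corepresented by an object $\widetilde F$, and $\Hb(\widetilde F,G)=0$. By \eqref{verdier} we have $\Hom(\pi_*\widetilde F,\pi_*M)\cong\Hom(F,\pi_*M)$ for all $M$, so $F\cong\pi_*\widetilde F$. Thus $\pi_*$ identifies a full triangulated subcategory of ${}^\perp\langle G\rangle$ with $\Perf(Y)$. Take $\pi^*$ to be the inverse.
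\end{proof}

\section{Bondal's object in a gluing}\label{sec:constr}

Fix a smooth and proper category $\cD$ and objects $Q,G$ with
\[
\Hb(Q,G)=0,
\]
and put $W(M)=\Hb(Q,M)$. Let $\cC$ be the gluing of $\cD$ and $\Perf(\CC)$ along $Q\oplus G$, in the sense of \cite[Section 4]{KL}. Its objects are triples $N=(M,U,\mu)$, where $M\in\cD$, $U\in\Perf(\CC)$, and
\[
\mu=(\alpha,\psi)\colon U\otimes(Q\oplus G)\to M
\]
is closed of degree zero. Morphisms fit into a long exact sequence
\begin{equation}\label{lesC}
\cdots\to\Hb(N,N')\to\Hb(M,M')\oplus\Hb(U,U')\xrightarrow{\delta}\Hb(U\otimes(Q\oplus G),M')\to\cdots
\end{equation}
with $\delta(f,g)=f\mu-\mu'(g\otimes1)$. The category $\cC$ is smooth and proper. We regard $\cD$ as the subcategory of triples $(M,0,0)$. Its inclusion has the right adjoint $r(M,U,\mu)=M$.

The object $E=(Q\oplus G,\CC,\mathrm{id})$ satisfies $\Hb(E,N)=U$. Hence $E$ is exceptional and
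\begin{equation}\label{char}
\cC=\langle\cD,E\rangle,\qquad rE\cong Q\oplus G.
\end{equation}
An enhanced category with a semiorthogonal decomposition is the gluing of its factors \cite[Section 4]{KL}, so these properties characterize $\cC$.

\begin{lemma}\label{lem:P}
The object $P=(G,\CC,\mathrm{pr}_G)$ is exceptional. A triple lies in $P^\perp$ if and only if $\alpha$ induces an isomorphism $U\cong W(M)$. For $N,N'\in P^\perp$ there is a long exact sequence
\begin{equation}\label{les}
\cdots\to\Hb(N,N')\xrightarrow{r}\Hb(M,M')\xrightarrow{d}\Hb(W(M)\otimes G,M')\to\cdots,
\end{equation}
where $d(f)=f\psi-\psi'(W(f)\otimes1)$.
\end{lemma}

\begin{proof}
By \eqref{lesC}, $\Hb(P,N)\cong\Cone(U\to W(M))[-1]$. Since $W(G)=0$, this gives the first two claims. For $N,N'\in P^\perp$, the component $\Hb(U,U')\to\Hb(U\otimes Q,M')$ of $\delta$ is invertible. Cancelling it yields \eqref{les}.
\end{proof}

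\begin{definition}
We put $\cT=\cT(Q,G)=P^\perp\subset\cC$.
\end{definition}

Thus $\cC=\langle\cD,E\rangle=\langle\cT,P\rangle$, and $\cT$ is smooth and proper. We write its objects as pairs $(M,\psi)$ with $\psi\colon W(M)\otimes G\to M$. It contains every $M\in\cD$ with $W(M)=0$, in particular $G$. The functor $r\colon\cT\to\cD$ has a section $s$ and a left adjoint $\ell$, given by
\[
s(M)=(M,0),\qquad \ell(M)=\Cone\big(\Hb(P,M)\otimes P\to M\big).
\]

\begin{example}\label{ex:HW}
Take $\cD=D^b(\PP^1)$, $Q=\cO_0$ and $G=\cO_\infty[n]$. For $n=0$, $\cC$ is the derived category of Bondal's quiver and $P$ is Bondal's object. Other values of $n$ change the degree of one arrow. By \cite{HW}, $\cT$ admits a stability condition exactly when $n\ne0$.
\end{example}

\begin{lemma}\label{lem:euler}
The functors $r$ and $s$ identify $K_0(\cT)$ with $K_0(\cD)$, and
\[
\chi_\cT(a,b)=\chi_\cD\big(a-\chi_\cD(Q,a)[G],\,b\big).
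\]
In particular $\Kn(\cT)=\Kn(\cD)$. If this group is finitely generated, the two forms have the same determinant on it.
\end{lemma}

\begin{proof}
For $N=(M,\psi)$, the map $\psi$ defines a morphism $W(M)\otimes G\to N$ in $\cT$ with cone $s(\Cone\psi)$. Hence $[N]=[s(M)]$. The formula follows from \eqref{les}. The map $a\mapsto a-\chi_\cD(Q,a)[G]$ is unipotent because $\chi_\cD(Q,G)=0$, and it fixes the radical of $\chi_\cD$. This gives the remaining claims.
\end{proof}

\begin{lemma}\label{lem:res}
The functor $r$ induces an equivalence $\cT/\langle G\rangle\simeq\cD/\langle G\rangle$. If $(\cD,\pi^*,\pi_*)$ is a categorical resolution of $Y$ and $\pi_*G=0$, then $(\cT,\ell\pi^*,\pi_*r)$ is a categorical resolution of $Y$.
\end{lemma}

\begin{proof}
As $rP=G$, the cone of the unit $M\to r\ell M$ lies in $\langle G\rangle$. The cone of the counit $\ell rN\to N$ is the projection of $(0,U,0)$ to $P^\perp$. By the triangle $G\to P\to(0,\CC,0)$, this projection is $U\otimes G[1]$. Both $r$ and $\ell$ fix $G$, so they descend to inverse equivalences between the quotients. Finally, $\ell\pi^*$ is left adjoint to $\pi_*r$, and $\pi_*\pi^*\to\pi_*r\ell\pi^*$ is invertible because $\pi_*G=0$.
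\end{proof}

The next lemma extends the regrading of \cite{HW}. By Example~\ref{ex:HW}, the shift cannot be omitted.

\begin{lemma}\label{lem:stab}
If $\cD$ admits a stability condition, then so does $\cT(Q,G[n])$ for all $n\gg0$.
\end{lemma}

\begin{proof}
Let $(\cD^{\le0},\cD^{\ge0})$ be the t-structure of the stability condition and $S$ the Serre functor. Choose $c$ with $SQ\in\cD^{\ge-c}$. For $M\in\cD^{\le0}$ and $i>c$ we have $\Hom(Q,M[i])=\Hom(M,SQ[-i])^*=0$. After replacing $G$ by $G[n]$ with $n\gg0$, we may thus assume that
\begin{equation}\label{conn}
W(M)\otimes G\in\cD^{\le-1}\quad\text{for all }M\in\cD^{\le0}.
\end{equation}
Put $\cT^{\le0}=r^{-1}\cD^{\le0}$ and $\cT^{\ge0}=r^{-1}\cD^{\ge0}$. By \eqref{les} and \eqref{conn},
\begin{equation}\label{bij}
r\colon\Hom(N,N')\to\Hom(rN,rN')\ \text{ is bijective for }N\in\cT^{\le0},\ N'\in\cT^{\ge0}.
\end{equation}
In particular $\Hom(\cT^{\le0},\cT^{\ge1})=0$.

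Given $N=(M,\psi)$, let $\iota\colon M_1=\tau_{\le0}M\to M$ be the truncation. By \eqref{conn} there is a $\psi_1$ with $\psi(W(\iota)\otimes1)=\iota\psi_1$. By \eqref{les}, $\iota$ lifts to a morphism $(M_1,\psi_1)\to N$, whose cone lies in $\cT^{\ge1}$. So we have a bounded t-structure on $\cT$ for which $r$ is t-exact.

On hearts, $r$ is fully faithful by \eqref{bij} and essentially surjective because $rs=\mathrm{id}$. Transport the stability function along this equivalence of abelian categories. The Harder--Narasimhan and support properties are preserved.
\end{proof}

For $Y$-linear categories we use the framework of \cite{Pe}. In it, adjoints of $Y$-linear functors are $Y$-linear. Let $y\in Y$ be a closed point. We say that an object is \emph{defined at $y$} if it is the image of $\CC$ under a given $Y$-linear functor from $\Perf(y)$.

\begin{lemma}\label{lem:lin}
Suppose that $\cD$ is $Y$-linear and that $Q,G$ are defined at $y$. Then $\cT$, $r$, $s$ and $\ell$ are $Y$-linear.
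\end{lemma}

\begin{proof}
The category $\cC$ is the lax fibre product of $\mathrm{id}_\cD$ and the $Y$-linear functor $-\otimes(Q\oplus G)\colon\Perf(y)\to\cD$. Hence $\cC$, $r$ and the inclusion of $\cD$ are $Y$-linear. The object $P$ is defined at $y$, so $\cC=\langle\cT,P\rangle$ is a $Y$-linear decomposition and $\ell$ is $Y$-linear. The functor $W$ is right adjoint to $-\otimes Q\colon\Perf(y)\to\cD$. Therefore $W$ and the counit $\mathrm{ev}$ are $Y$-linear, and so is $s(M)=(M,W(M),(\mathrm{ev},0))$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{The non-existence of minimal resolutions}

The main step is a splitting lemma.

\begin{lemma}\label{lem:key}
Let $\cD$ be a smooth and proper category, $H\in\cD$, and $q\colon\cD\to\cD/\langle H\rangle$ the quotient functor. Let
\[
H^{\oplus v}\xrightarrow{\ \psi\ }M\longrightarrow M'
\]
be an exact triangle and put $b=\dim\Hb(M',M)$. If $v>b+1$ and $v^2>\dim\End(qM)$, then $\dim\Hb(qM,qM)=b$.
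\end{lemma}

\begin{proof}
\emph{Step 1: matrices lift to $M$.} The algebra $\Mat_v(\CC)$ acts on $H^{\oplus v}$. Consider the finite-dimensional algebra
\[
\mathfrak A=\{(a,f)\in\Mat_v(\CC)\times\End(M): f\psi=\psi a\}.
\]
The cokernel of $\End(M)\to\Hom(H^{\oplus v},M)$, $f\mapsto f\psi$, embeds into $\Hom(M'[-1],M)$. So the image of $\mathfrak A$ in $\Mat_v(\CC)$ has codimension at most $b$. By Burnside's theorem, a proper unital subalgebra of $\Mat_v(\CC)$ preserves a nonzero proper subspace, and hence has codimension at least $v-1>b$. Therefore $\mathfrak A\to\Mat_v(\CC)$ is surjective. By Wedderburn's principal theorem it has a linear multiplicative section $a\mapsto(a,\varphi(a))$, which need not be unital.

\emph{Step 2: the triangle splits.} Since idempotents split in $\cD$, we get $M=M_0\oplus B^{\oplus v}$, where $\varphi(a)$ acts by zero on $M_0$ and by the matrix $a$ on $B^{\oplus v}$. The relations $\varphi(a)\psi=\psi a$ show that $\psi=(0,\theta^{\oplus v})$ for some $\theta\colon H\to B$. With $B'=\Cone\theta$ we obtain $M'\cong M_0\oplus B'^{\oplus v}$.

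If $qB\neq0$, then $\dim\End(qM)\ge v^2$, which is excluded. So $B\in\langle H\rangle$. It follows that $\langle B,B'\rangle=\langle H\rangle$ and $qM\cong qM_0$.

Each of the spaces $\Hb(M_0,B)$, $\Hb(B',M_0)$ and $\Hb(B',B)$ occurs at least $v$ times as a summand of $\Hb(M',M)$. As $v>b$, we conclude that
\[
\Hb(M_0,B)=\Hb(B',M_0)=\Hb(B',B)=0,\qquad\dim\Hb(M_0,M_0)=b.
\]

\emph{Step 3: passing to the quotient.} Both $M_0$ and $B'$ are left orthogonal to $B$. By \eqref{verdier}, the spaces $\Hb(M_0,M_0)$ and $\Hb(B',M_0)=0$ are unchanged in $\cD/\langle B\rangle$. By \eqref{verdier} again, $\Hb(M_0,M_0)$ is unchanged in the further quotient by $\langle B'\rangle$. That quotient is $\cD/\langle H\rangle$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $Y$ be a singular projective scheme. There are categorical resolutions $\cT_v$, $v\ge1$, with the following properties.
\begin{enumerate}
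\item Each $\cT_v$ is admissible in the derived category of a smooth projective variety and admits a stability condition. Its pushforward to $D^b(Y)$ is a Verdier quotient.
\item Every categorical resolution of $Y$ is dominated by only finitely many $\cT_v$.
\end{enumerate}
A projective scheme has a minimal categorical resolution if and only if it is smooth.
\end{theorem}

\begin{proof}
Take $\cD$ and $G$ from Lemma~\ref{lem:start}. Choose $Q_0$ with $\Perf(Y)=\langle Q_0\rangle$ and put $Q=\pi^*Q_0$. Then
\begin{equation}\label{W}
W(M)=\Hb(Q_0,\pi_*M)\quad\text{for all }M\in\cD,
\end{equation}
and in particular $\Hb(Q,G)=0$. Define
\[
\cT_v=\cT(Q,G^{\oplus v}[n_v]),
\]
where $n_v$ is chosen by Theorem~\ref{thm:li} and Lemma~\ref{lem:stab} so that $\cT_v$ admits a stability condition. By Lemma~\ref{lem:res}, $\cT_v$ is a categorical resolution and $\pi_*r$ is a Verdier quotient. A proper gluing of derived categories of smooth projective varieties is admissible in another such category \cite[Theorem 4.15]{O16}. This applies to $\cC$, hence to $\cT_v$, and proves (1).

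For (2), let $\cM$ be a categorical resolution with $\cM=\langle R\rangle_n$, and let $F\in D^b(Y)$ be the pushforward of $R$. Every perfect complex is a pushforward from $\cM$, so $\Perf(Y)\subset\langle F\rangle_n$. By Theorem~\ref{thm:lo}, $\langle F\rangle$ contains the skyscraper sheaf $\cO_y$ of a singular point. Since $\Hb(\cO_y,\cO_y)$ is infinite-dimensional,
\begin{equation}\label{inf}
\dim\Hb(F,F)=\infty.
\end{equation}
Put $e=\dim\Hb(R,R)$ and $w=\dim\Hb(Q_0,F)$. Both are finite, and $w>0$ because $F\ne0$. We claim that $\cT_v$ does not dominate $\cM$ once
\[
v>e+2w^2+1\qquad\text{and}\qquad v^2>\dim\End(F).
\]

Suppose that it does. The image of $R$ is then an object $N=(M,\psi)$ with $\pi_*M\cong F$ and $\dim\Hb(N,N)=e$. By \eqref{W}, $\dim W(M)=w$. Put $H=W(M)\otimes G[n_v]$, so that $\psi\colon H^{\oplus v}\to M$. As $w>0$, we have $\langle H\rangle=\langle G\rangle$.

Compare the map $d$ of \eqref{les} with the map $d_0(f)=f\psi$. Both go from $\Hb(M,M)$ to $\Hb(H^{\oplus v},M)$, and
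\[
\dim\ker d+\dim\operatorname{coker}d=e,\qquad
\dim\ker d_0+\dim\operatorname{coker}d_0=\dim\Hb(\Cone\psi,M).
\]
The difference $d-d_0$ factors through $\Hb(W(M),W(M))$, so the ranks of $d$ and $d_0$ differ by at most $w^2$. Hence $\dim\Hb(\Cone\psi,M)\le e+2w^2$. Lemma~\ref{lem:key}, applied with $q=\pi_*$, gives $\dim\Hb(F,F)\le e+2w^2$. This contradicts \eqref{inf} and proves (2).

By (2), a singular $Y$ has no minimal resolution. If $Y$ is smooth, every resolution dominates $D^b(Y)$ by means of $\pi^*$.
\end{proof}

\subsection{Linear resolutions}

In the preceding proof $Q$ was a pullback from $Y$, so Lemma~\ref{lem:lin} was not available. We now use only objects defined at a point, and apply the construction four times.

\begin{theorem}\label{thm:linear}
Let $Y$ be a singular normal projective Gorenstein variety and $\pi\colon Z\to Y$ a projective crepant resolution. There is a $Y$-linear categorical resolution $\cT$, admitting a stability condition, for which no embedding $\varepsilon\colon D^b(Z)\to\cT$ satisfies
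\begin{equation}\label{omega}
\varepsilon(M\otimes\pi^*\omega_Y)\cong\varepsilon(M)\otimes\omega_Y\quad\text{for all }M.
\end{equation}
\end{theorem}

Theorem~\ref{intro:linear} follows. Indeed, in both of its cases an embedding into $D^b(Z)$ is an equivalence by Lemma~\ref{lem:indec}, and the resulting functor $D^b(Z)\to\cT$ satisfies \eqref{omega}.

\begin{proof}
\emph{Step 1: the construction.} The variety $Y$ has canonical singularities, so $D^b(Z)$ is a categorical resolution, and the fibres of $\pi$ are rationally chain connected \cite{HM}. Let $\nu\colon\PP^1\to Z$ be the normalization of a rational curve contracted to a point $y$, and let $x$ be a point of this curve. Put $K=\nu_*\cO(-1)$, so that $\pi_*K=0$.

Let $\cD_0=D^b(Z)\oplus\Perf(y)$, and let $I$ be the exceptional generator of the second summand. Setting $\pi_*I=0$ makes $\cD_0$ a $Y$-linear resolution. It has a stability condition by Theorem~\ref{thm:li}. The objects
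\[
Q_1=\cO_x,\qquad G_1=I,\qquad Q_2=I,\qquad G_2=K
\]
are defined at $y$ and satisfy $\Hb(Q_j,G_j)=0$ and $\pi_*G_j=0$ for $j=1,2$.

A \emph{move of type $j$} replaces the category by $\cT(Q_j,G_j[n])$, both objects $Q_i$ by $\ell Q_i$, and both objects $G_i$ by $sG_i$. We have
\[
\Hb(\ell Q_i,N)=\Hb(Q_i,rN),\qquad rs=\mathrm{id}.
\]
Together with Lemmas~\ref{lem:res} and~\ref{lem:lin}, this shows that the new category is a $Y$-linear resolution and that the new objects have all the properties just listed. So moves can be iterated. By Lemma~\ref{lem:stab}, we can choose $n$ of either parity so that a stability condition persists.

Identify all Grothendieck groups with $K_0(\cD_0)$ through $r$, and let $\chi_0$ be the Euler form of $\cD_0$. Define
\[
\rho=\chi_0(\cO_x,-),\qquad t=\chi_0(K,-),\qquad u=\chi_0(I,-).
\]
Up to sign, these are the rank, the degree on $\PP^1$, and the coefficient of $[I]$. They are linearly independent and invariant under $-\otimes\omega_Y$. Moves change neither the classes $[G_i]$ nor the functionals $\chi(Q_i,-)$. By Lemma~\ref{lem:euler}, a move of type $1$ or $2$ therefore precomposes the first argument of the Euler form with $\xi^{\pm1}$ or $\eta^{\pm1}$ respectively, where
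\[
\xi(a)=a+\rho(a)[I],\qquad\eta(a)=a+u(a)[K].
\]
The exponent is determined by the parity of $n$. From $\rho(I)=\rho(K)=u(K)=0$ and $u(I)=1$ one computes $\eta\xi\eta^{-1}\xi^{-1}(a)=a+\rho(a)[K]$. Four moves thus produce a resolution $\cT$ with
\[
\chi_\cT(a,b)=\chi_0(a,b)+\rho(a)t(b).
\]
We have $\Kn(\cT)=\Kn(Z)\oplus\mathbb Z[I]$ and $\det\chi_\cT=\det\chi_Z$.

\emph{Step 2: the obstruction.} Let $m=\dim Z\ge2$. Since $\omega_Z=\pi^*\omega_Y$, Serre duality on $Z$ gives
\begin{align*}
\Delta(a,b)&:=\chi_\cT(a,b)-(-1)^m\chi_\cT(b,a\otimes\omega_Y)\\
&\phantom{:}=(1-(-1)^m)\,u(a)u(b)+\rho(a)t(b)-(-1)^m\,t(a)\rho(b).
\end{align*}
Suppose that $\varepsilon$ exists. Apply it to objects representing a basis of $\Kn(Z)$. The images span a hyperplane $V\subset\Kn(\cT)_{\mathbb Q}$ on which $\chi_\cT$ is isometric to $\chi_Z$. By \eqref{omega} and Serre duality, $\Delta$ vanishes on $V\times V$.

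If $m$ is odd, then $\Delta$ has rank $3$. This is impossible, because a form which vanishes on a hyperplane has rank at most $2$.

If $m$ is even, then $\Delta=\rho\wedge t$, so $V=\ker(c_1\rho+c_2t)$ for some rational $(c_1,c_2)\ne(0,0)$. The nonzero class $z=c_1[\cO_x]+c_2[K]$ satisfies
\[
\chi_\cT(z,-)=c_1\rho+c_2t,\qquad\chi_\cT(z,z)=c_2^2\,\chi_Z(K,K).
\]
If $\chi_\cT(z,z)=0$, then $z$ lies in the left radical of $\chi_\cT|_V$, which is impossible. By Riemann--Roch, $\chi_Z(K,K)=0$ for $m>2$. Hence $m=2$ and $c_2\neq0$. The curve is then a $(-2)$-curve, so $\chi_Z(K,K)=2$. The decomposition $\mathbb Qz\oplus V$ now gives
\[
\det\chi_Z=\det\chi_\cT=2\det\chi_Z\quad\text{in }\mathbb Q^\times/(\mathbb Q^\times)^2,
\]
a contradiction.
\end{proof}

\subsection{A counterexample inside a geometric resolution}

Let $Y\subset\PP^4$ be a general quintic with a triple point $y$, and let $\pi\colon Z\to Y$ be the blowup of $y$. Then $Z$ is a general member of the very ample anticanonical system of $\mathrm{Bl}_y\PP^4$. So $Z$ is smooth, $\omega_Z\cong\cO_Z$, and the exceptional divisor is a smooth cubic surface $\Sigma$. Every line on $\Sigma$ has normal bundle $\cO(-1)^{\oplus2}$ in $Z$.

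Choose skew lines $L_1,L_2\subset\Sigma$ and a line $L\subset\Sigma$ meeting both. The sheaves $K_i=\cO_{L_i}(-1)$ are spherical, mutually orthogonal, and killed by $\pi_*$.

\begin{theorem}\label{thm:geom}
The category $\cT=\cT(K_1,K_2)$ has the following properties.
\begin{enumerate}
\item There is a projective resolution $g\colon X\to Y$, an isomorphism over $Y\setminus\{y\}$, with
\[
D^b(X)=\langle D^b(Z),E_1,\dots,E_8\rangle=\langle\cT,E'_1,\dots,E'_8\rangle
\]
for exceptional objects $E_i,E'_i$.
\item The subcategory $\cT\subset D^b(X)$ is $Y$-linear, and $(\cT,g^*,g_*)$ is a weakly crepant categorical resolution.
\item $\cT$ admits a stability condition.
\item No nonzero smooth and proper category embeds into both $D^b(Z)$ and $\cT$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) We use Orlov's formula \cite{O92} for the blowup $\gamma\colon V'\to V$ of a smooth threefold along a smooth curve $\Gamma$:
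\[
D^b(V')=\langle\gamma^*D^b(V),\Psi D^b(\Gamma)\rangle.
\]
Here $\Psi$ is pullback to the exceptional divisor followed by pushforward to $V'$.

Let $Z_1=\mathrm{Bl}_LZ$. Its exceptional divisor is $F_1=L\times\PP^1$, with normal bundle $\cO(-1,-1)$. The strict transforms of $L_1$ and $L_2$ each meet $F_1$ transversally in one point. Choose $\Gamma=L\times\{\mathrm{pt}\}$ avoiding these two points, and let $\gamma\colon Z_2\to Z_1$ be the blowup of $\Gamma$. The strict transform $F\cong F_1$ has normal bundle $\cO(-1,-2)$, and $\omega_{Z_2}|_F=\cO(-1,0)$.

Put $A=\cO_F(0,-1)$. It is exceptional, because the normal bundle of $F$ is acyclic. Both $A$ and $A\otimes\omega_{Z_2}$ have degree $-1$ on the fibres of $F\to L$, so both push forward to zero on $Z$. By Serre duality, $A\in{}^\perp D^b(Z)$. This orthogonal has the full exceptional collection
\[
\gamma^*\cO_{F_1}(-1,0),\quad\gamma^*\cO_{F_1},\quad\Psi\cO_\Gamma,\quad\Psi\cO_\Gamma(1).
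\]
We have $\Hb(\gamma^*\cO_{F_1},\Psi\cO_\Gamma)=\Hb(\cO_{F_1},\cO_\Gamma)=\CC$, and $A$ is the kernel of the surjection $\gamma^*\cO_{F_1}\to\Psi\cO_\Gamma$. So $A$ arises by a mutation. After further mutations it is the last member of a full exceptional collection in this orthogonal.

Let $\beta\colon X\to Z_2$ be the blowup of the strict transforms $\widetilde L_1$ and $\widetilde L_2$. Let $f\colon X\to Z$ be the composite and $g=\pi f$. The objects $B_i=\Psi\cO_{\widetilde L_i}(-1)$ are mutually orthogonal, and ${}^\perp f^*D^b(Z)$ has a full exceptional collection of length $8$ in which $\beta^*A,B_1,B_2$ are consecutive. By transversality,
\[
\Hb(\beta^*A,B_i)=\Hb(A,\cO_{\widetilde L_i}(-1))=\CC[-1].
\]
The right mutation of $\beta^*A$ through $B_1,B_2$ is therefore an exceptional object $E$ in a triangle
\[
B_1\oplus B_2\to E\to\beta^*A.
\]
As $f_*B_i=K_i$ and $f_*\beta^*A=0$, we get $f_*E\cong K_1\oplus K_2$. By \eqref{char},
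\[
\langle f^*D^b(Z),E\rangle\simeq\cC=\langle\cT,P\rangle,\qquad r=f_*.
\]
Mutate the collection so that $E_1=E$. Then (1) holds with $E_1'=P$ and $E_i'=E_i$ for $i>1$.

(2) The objects $E$ and $P=\Cone(f^*K_1\to E)$ are supported over $y$, so they are fixed by tensoring with $g^*\cO_Y(j)$. These line bundles therefore preserve $\cC$ and $\cT$. Since the $\cO_Y(j)$ generate $\Perf(Y)$, the subcategory $\cT$ is $Y$-linear.

For $R\in\Perf(Y)$, Serre duality gives $\Hb(K_i,\pi^*R)=0$. The case $i=1$ shows that $g^*R\in\cT$. The case $i=2$, with \eqref{les} and the crepancy of $\pi$, gives
\[
\Hb(N,g^*R)\cong\Hb(f_*N,\pi^*R)\cong\Hb(g_*N,R)\quad\text{for all }N\in\cT.
\]

(3) The spherical twist \cite{ST} in $K_2$ fixes $K_1$ and sends $K_2$ to $K_2[-2]$. Hence $\cT\simeq\cT(K_1,K_2[2n])$ for every $n$. Apply Theorem~\ref{thm:li} and Lemma~\ref{lem:stab}.

(4) By Lemma~\ref{lem:indec} it suffices to exclude an embedding $D^b(Z)\to\cT$. The two numerical Grothendieck groups have the same rank by Lemma~\ref{lem:euler}, so an embedding would make $\chi_Z$ and $\chi_\cT$ isometric over $\mathbb Q$. The form $\chi_Z$ is skew-symmetric. But if $a$ is the class of an ample line bundle on $Z$, then
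\[
\chi_\cT(a,a)=-\chi_Z(K_1,a)\,\chi_Z(K_2,a)=-\deg(a|_{L_1})\deg(a|_{L_2})\neq0.\qedhere
\]
\end{proof}

\end{document}
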